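\documentclass{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}
\renewcommand{\S}{{\mathbb{S}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\K}{{\mathbb{K}}}
\newcommand{\Disk}[1]{{\mathbb{D}^{#1}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\ff}{{\mathfrak{f}}}
\newcommand{\fg}{{\mathfrak{g}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\numberwithin{equation}{section}

\begin{document}

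\title[Fillable contact structures without semipositive fillings]{A contact
  manifold can lose all its semipositive fillings and remain fillable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Niederkr\"uger and van~Koert showed that the connected sum with a
  suitable contact sphere leaves any contact manifold without
  semipositive fillings.  We prove that in dimension at least $7$ this
  can be done with a sphere that is itself strongly fillable and
  homotopically standard.  Thus every strongly fillable contact
  structure in these dimensions is homotopic to a strongly fillable one
  that has no semipositive filling, not even a weak one.  In all
  dimensions $\ge 5$ the same construction removes every Liouville
  filling, which settles a problem of Bowden, Gironella, Moreno and
  Zhou.  We also obtain Liouville fillable contact structures on $\S^5$
  that are not Weinstein fillable.
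\end{abstract}

\maketitle

A contact manifold can bound a symplectic manifold in several ways.  In
order of increasing generality there are \emph{Weinstein},
\emph{Liouville}, \emph{strong} and \emph{weak} fillings, and one would
like to know which of them can be destroyed by a local change of the
contact structure.  Starting from examples of Presas \cite{Presas},
Niederkr\"uger and van~Koert \cite{NvK} found on every odd sphere of
dimension at least $3$ a contact structure that contains a plastikstufe.
By \cite{Niederkrueger}, the connected sum of this sphere with any
contact manifold has no semipositive strong filling.

Their result has since been strengthened in two directions.  Borman,
Eliashberg and Murphy \cite{BEM} constructed an overtwisted structure in
every almost contact class.  Bowden, Gironella, Moreno and Zhou
\cite{BGMZ} found non-fillable spheres of dimension at least $5$ that
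are tight and \emph{homotopically standard}, i.e.\ homotopic to the
standard structure through almost contact structures.  Completing their
work, Zhou \cite{ZhouTorsion} showed that in these dimensions every
tight contact structure is homotopic to a tight one without weak
fillings.  All of these constructions destroy every strong filling at
once.  The finer modification given in \cite{BGMZ} turns a Weinstein
fillable structure with torsion first Chern class into one that is
Liouville but not Weinstein fillable, in dimension at least $7$.  That
paper leaves open the case of dimension~$5$, and the existence of
strongly but not Liouville fillable structures on $\S^{2n+1}$ for every
$n\ge 2$.  Examples of the latter kind were known on special manifolds,
such as certain Brieskorn $3$--spheres \cite{Ghiggini} and real
projective spaces (\cite{ZhouRP}, \cite{GN}).

In this paper we remove all Liouville fillings, and in dimension at
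least $7$ all semipositive fillings, of an arbitrary contact manifold
without giving up its strong fillability.  For this we construct
fillable contact spheres that force prescribed spherical classes into
the fillings of any connected sum.  All contact manifolds are closed and
cooriented.

\begin{defi}
  A symplectic manifold $(W,\omega)$ of dimension $2n+2$ is
  \textbf{semipositive} if no class $A\in\pi_2(W)$ satisfies
  $\omega(A)>0$ and $2-n\le c_1(A)<0$.
\end{defi}

\begin{theorem}\label{main}
  Let $n\ge 2$.  For every integer $k\ge 0$ there is a homotopically
  standard contact structure $\xi_k$ on $\S^{2n+1}$ with the following
  properties.
  \begin{itemize}
  \item[(a)] It has a strong filling whose first Chern class maps
    $\pi_2$ into $k\Z$.  For $k\ge 1$ this is a Liouville filling.
  \item[(b)] Let $(M,\xi)$ be any $(2n+1)$--dimensional contact
    manifold, not necessarily connected, and let $(W,\omega)$ be a
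    semipositive weak filling of $(M,\xi)\#(\S^{2n+1},\xi_k)$.  Then
    there is a class $A\in\pi_2(W)$ with $c_1(A)=k$.  For $k=0$ there is
    such a class with $\omega(A)>0$.
  \end{itemize}
\end{theorem}

Here the base point lies in the sphere summand.  Our main application is
the following.

\begin{coro}\label{maincoro}
  Let $(M,\xi)$ be a contact manifold with $\dim M\ge 5$.  Then $\xi$
  can be changed in an arbitrarily small ball into a homotopic contact
  structure $\xi'$ such that:
  \begin{itemize}
  \item[(1)] If $\xi$ is strongly (weakly) fillable, then so is $\xi'$.
  \item[(2)] No weak filling of $\xi'$ is symplectically aspherical, is
    monotone, or has $c_1=0$.  In particular $\xi'$ is not Liouville
    fillable.
  \item[(3)] If $\dim M\ge 7$, then $\xi'$ has no semipositive weak
    filling.
  \end{itemize}
\end{coro}
\begin{proof}
  Let $\xi'=\xi\#\xi_0\#\xi_1$.  The boundary connected sum of fillings
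  gives (1).  A semipositive weak filling of $\xi'$ contains spherical
  classes $A$ and $B$ with $c_1(A)=0<\omega(A)$ and $c_1(B)=1$.  This
  excludes the fillings in (2), all of which are semipositive.  For
  large $m$ the class $mA-B$ has positive area and Chern number $-1$,
  and this contradicts semipositivity if $n\ge 3$.
\end{proof}

\begin{coro}\label{secondcoro}
  Let $n\ge 2$.
  \begin{itemize}
  \item[(1)] If $(M^{2n+1},\xi)$ is Liouville fillable and $c_1(\xi)$
    does not take the value $1$ on $\pi_2(M)$, then $\xi$ is homotopic
    to a structure that is Liouville but not Weinstein fillable.
  \item[(2)] Up to contactomorphism, $\S^{2n+1}$ carries infinitely many
    homotopically standard contact structures that are strongly but not
    Liouville fillable, and infinitely many that are Liouville but not
    Weinstein fillable.
  \end{itemize}
\end{coro}
\begin{proof}
  For a Weinstein domain $W$ of dimension at least $6$, the map
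  $\pi_2(\partial W)\to\pi_2(W)$ is onto.  Hence neither the structure
  $\xi\#\xi_1$ in (1) nor any $\xi_k$ with $k\ge1$ is Weinstein
  fillable.  For (2) take $\xi_0\#\xi_k$ and $\xi_k$ with $k\ge n$.  The
  fillings from Theorem~\ref{main}.(a) are then semipositive, and by (b)
  they cannot fill $\xi_0\#\xi_l$ or $\xi_l$ for $0<l<k$.
\end{proof}

\begin{remark}
  Both bounds on the dimension in Corollary~\ref{maincoro} are sharp.
  Every symplectic $6$--manifold is semipositive, and the only fillable
  contact structure on $\S^3$ is the standard one.  We do not know
  whether the condition on $c_1(\xi)$ in Corollary~\ref{secondcoro}.(1)
  is necessary.
\end{remark}

The idea of the proof is the following.  We obtain our spheres by
contact $(+1)$--surgery on a Legendrian link.  Any filling can then be
enlarged to one in which the components of the link bound disjoint
Lagrangian disks.  The link is chosen in such a way that the Floer
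homology of one of these disks is a local system of rank one on
$\S^1\times\S^{n-1}$, whose monodromy $t$ has degree $\pm 2k$.  For
$k=0$, another disk forces $1+t$ to be invertible too.  This cannot
happen over the field $\F_2$, which is the coefficient ring for a
Liouville filling, but it can happen over a Novikov ring.

Several ingredients are borrowed.  Simplifying the topology by contact
surgery and then taking connected sums is the strategy of \cite{NvK} and
\cite{BGMZ}.  Like \cite{BGMZ}, we start from the Liouville domains with
disconnected boundary of Massot, Niederkr\"uger and Wendl \cite{MNW}.
The relation between $(+1)$--surgery and Lagrangian disks is used in
\cite{CET}.  Lazarev and Sylvan \cite{LS} remove Lagrangian disks in
order to invert primes in a Fukaya category, and Treumann and Zaslow
\cite{TZ} obstruct exact Lagrangian fillings by counting points over
finite fields.  Our algebraic tools are those of Ganatra, Pardon and
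Shende (\cite{GPS1}, \cite{GPS2}).

\section{The Legendrian spheres $\Lambda_\Gamma$}\label{sec:saucers}

In this section we describe Legendrian unknots with the property that a
known piece can be split off from any of their Lagrangian fillings.

Let $(x,y,z)$ be the coordinates on $J^1\R^n$, and consider the
symplectization $\R_+\times J^1\R^n$ with the form
$\lambda=r\,(dz-y\,dx)$.  Call a smooth function $h(r,x)$
\emph{admissible} if $2h+3r\,\partial_rh>0$ at all points where $h\ge0$
and $\partial_xh=0$.  In this case $\{\eta^2=h(r,x)\}$ is a manifold,
and the map
\begin{equation*}
  (r,x,\eta)\longmapsto
  \bigl(r,\;x,\;y=3\eta\,\partial_xh,\;z=\eta\,(2h+3r\,\partial_rh)\bigr)
\end{equation*}
embeds it into the symplectization.  Denote the image by $C(h)$.  Since
$d(2r\eta^3)=z\,dr+ry\,dx$ on $C(h)$, we have
\begin{equation}\label{eq:primitive}
  \lambda|_{C(h)}=d\bigl(3r^2\eta\,\partial_rh\bigr)\;,
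\end{equation}
so that $C(h)$ is an exact Lagrangian.  If $h$ does not depend on $r$,
then $C(h)$ is the cylinder over the Legendrian with front
$z=\pm2h^{3/2}$.

Given functions $f_0,\dotsc,f_m$ on $\R^n$, we write $[f_0,\dotsc,f_m]$
for a function
\begin{equation*}
  f_0+\sum_{j=1}^m\rho_j(r)\,(f_j-f_{j-1})\;.
\end{equation*}
Here $\rho_j$ rises from $0$ to $1$ with positive derivative on an open
interval $I_j$ and is locally constant elsewhere, and the intervals
$I_1<\dotsb<I_m$ have disjoint closures.  If $f_0\le\dotsb\le f_m$ and
$0$ is a regular value of each $f_j$, then this function is admissible.
Indeed, at a zero where the $r$--derivative vanishes, it has the same
$1$--jet in $x$ as one of the $f_j$.  For the same reason the linear
interpolation between $[f_0,\dotsc,f_m]$ and $[f_0,f_m]$ is then
admissible, provided that the interval for $[f_0,f_m]$ contains all
$I_j$.

Now let $\Gamma\subset\{x_1>2\}$ be a point or an embedded circle, with
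a fixed product neighborhood.  We choose functions $h_0\le h_1\le h_2$
as follows.
\begin{itemize}
\item The function $h_0$ is radial, has a non-degenerate maximum at the
  origin and negative radial derivative for $0<|x|<2$.  It vanishes for
  $|x|=1$, and it equals a constant $h_-<0$ for $|x|\ge2$.
\item We set $h_2=h_0\circ\psi$, where $\psi$ is a diffeomorphism with
  compact support in $\{x_1>0\}$ that moves points radially inwards and
  takes $\Gamma$ into the open unit ball.
\item The function $h_1$ differs from $h_0$ only close to $\Gamma$.
  There it is a non-increasing function of the normal radius, with
  regular value $0$ and a small positive non-degenerate maximum along
  $\Gamma$.
\end{itemize}
After multiplying these functions by a small constant, everything below
takes place over a prescribed neighborhood of the zero section.  Let
$\Lambda_\Gamma$ be the Legendrian sphere defined by $h_2$, let
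\begin{equation*}
  P_\Gamma:=C([h_-,h_1,h_2])\;,
\end{equation*}
and let $D_\Gamma$ be the component of $C([h_0,h_1])$ that lies over the
neighborhood of $\Gamma$.

If $\Gamma$ is a point, then $D_\Gamma$ is the standard filling of a
small unknot that links the Legendrian $\{x\in\Gamma,\,z=0\}$, and it
meets the cylinder over this Legendrian once transversely.  Such a disk
is called a \emph{linking disk} \cite{GPS2}.  If $\Gamma$ is a circle,
then $D_\Gamma$ is the product of the zero section of $T^*\S^1$ with a
linking disk of one dimension less.

\begin{propo}\label{saucer}
  Let $G=\{x\in\Gamma,\,z=0\}\subset J^1\R^n$.
  \begin{itemize}
  \item[(1)] $P_\Gamma$ is a Lagrangian disk with cylindrical end over
    $\Lambda_\Gamma$.  It meets $\R_+\times G$ in a set
    $\{r=r_1,\,x\in\Gamma,\,y=z=0\}$, along which its tangent space is
    spanned by the $\partial_{x_i}$ and $\partial_z$.
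  \item[(2)] $C([h_1,h_2])$ is disjoint from $\R_+\times G$.
  \item[(3)] A Hamiltonian isotopy with compact support over $\{x_1>0\}$
    carries $\R_+\times\Lambda_\Gamma$ to $C([h_2,h_0,h_1,h_2])$.
  \end{itemize}
\end{propo}
\begin{proof}
  Both $h_0$ and $h_2$ are radially non-increasing, and away from the
  origin their radial derivative is negative wherever their value
  exceeds $h_-$.  So the origin is the only critical point with
  non-negative value of any convex combination of $h_0$ and $h_2$.

  We can therefore deform $[h_-,h_1,h_2]$ through admissible functions
  first to $[h_-,h_2]$ and then to $[h_-,h_0]$.  The last one defines a
  disk, and hence so does the first.  If $\partial_rh\ge0$, then $z$
  vanishes on $C(h)$ only where $h=0$.  As $h_1$ is positive, constant
  and critical along $\Gamma$, this gives (2) and the rest of (1).

  By the first observation, $h_0+\rho(r)\,(h_2-h_0)$ is admissible for
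  every function $\rho$ with values in $[0,1]$.  Thus we can deform
  $h_2$ through admissible functions to $[h_2,h_0,h_2]$, and then to
  $[h_2,h_0,h_1,h_2]$.  The deformation has compact support in
  $\{x_1>0\}$, and by \eqref{eq:primitive} it is induced by a
  Hamiltonian isotopy as claimed.
\end{proof}

\section{The Liouville domains $X_k$}\label{sec:domains}

Let $Q=\S^1\times\S^{n-1}$ and $\gamma=\S^1\times\{q_0\}$.  Attach a
critical Weinstein handle to the disk cotangent bundle $D^*Q$ along the
positive unit conormal of $\{1\}\times\S^{n-1}$, and call the resulting
$2n$--dimensional domain $F$.  Its skeleton is
\begin{equation*}
  \fg=Q\cup E\;,
\end{equation*}
where the $n$--disk $E$ consists of the positive conormal rays and the
core of the handle.  Recall that a \emph{Liouville hypersurface} of a
contact manifold is an embedded Liouville domain of codimension one
whose Liouville form is the restriction of a contact form.  If $F$ is
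embedded in this way, then $Q$ and $E$ are Legendrian.  The Liouville
flow shrinks $F$ into any neighborhood of $\fg$, and we will do this
without changing the notation.

\begin{propo}\label{domain}
  For every $k\ge0$ there is a Liouville domain $(X_k,\lambda)$ of
  dimension $2n+2$ with the following properties.
  \begin{itemize}
  \item[(1)] The boundary $\partial X_k$ is a homotopy sphere, and it
    contains $F$ as a Liouville hypersurface.
  \item[(2)] $Q$ bounds a Lagrangian $P\cong\Disk{2}\times\S^{n-1}$ with
    $\lambda|_P=0$.  There is a closed $2$--form $\sigma$, supported in
    the interior of $X_k$, with integral $1$ over
    $\Disk{2}\times\{q_0\}$.
  \item[(3)] The class $c_1(X_k)$ is $k$ times an integral class.  The
    Maslov number of $\gamma\subset Q$, computed in $\partial X_k$, is
    $\pm2k$.
  \item[(4)] If $k=0$, then $\gamma$ lies in an open Legendrian disk
    $R\subset\partial X_0$.  In a suitable standard neighborhood of $R$,
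    the manifold $Q$ is the conormal of $\gamma$, and
    $\fg\subset\{x\in\gamma,\,z=0\}$.
  \end{itemize}
\end{propo}
\begin{proof}
  \emph{Step 1.}  We recall the domains of \cite{MNW}.  Take a totally
  real number field of degree $n$.  Its ring of integers is a lattice
  $\mathcal{O}\subset\R^n$, and its totally positive units $u$ act on
  \begin{equation*}
    \bigl\{(q,p)\in(\R^n/\mathcal{O})\times\R^n\bigm|
    p_1,\dotsc,p_{n-1}>0\bigr\}
  \end{equation*}
  by $(q,p)\mapsto(uq,u^{-1}p)$.  The action preserves $p\,dq$ and
  $\nu=p_1\dotsm p_n$.  By Dirichlet's unit theorem, the quotient is a
  torus bundle over $\T^{n-1}\times\R$, where the last coordinate is
  $\nu$.  The Liouville field $p\,\partial_p$ multiplies $\nu$ by $n$,
  so $V_0=\{|\nu|\le1\}$ is a Liouville domain with two boundary
  components.  The Liouville form vanishes on the section
  $\{q=0\}\cong\T^{n-1}\times[-1,1]$.  The bundle projection retracts
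  $V_0$ onto this Lagrangian, and $TV_0$ is the pull-back of its
  complexified tangent bundle.

  Embed $\T^{n-1}\times[-1,1]$ into the interior of a shell
  $\S^{n-1}\times I\subset\R^n$ so that it separates the two boundary
  spheres.  The shell is obtained from it by attaching handles of index
  $1\le j\le n-1$ on either side.  For each of them, attach to $V_0$ a
  Weinstein handle modeled on $T^*\Disk{j}\times\C^{n-j}$ with the
  complexified framing, and extend the Lagrangian by
  $\Disk{j}\times\R^{n-j}$.  We call this a \emph{coupled} handle.  The
  result is a Liouville domain $V$ whose two boundary components are
  joined by a Lagrangian $\S^{n-1}\times I$ on which the Liouville form
  vanishes.  The retraction and the description of the tangent bundle
  extend over coupled handles.  Hence $TV$ has a complex trivialization
  that complexifies the standard framing of the shell.

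  \emph{Step 2.}  Let $X'=V\times D^*\S^1$ with rounded corners, and let
  $P\cong\S^{n-1}\times\Disk{2}$ be the product of the shell with a
  cotangent fiber.  We identify $\partial P$ with $Q$, and denote the
  product trivialization of $TX'$ by $\tau$.  Extend the projection of
  the shell onto $I=[-1,1]$ to a function $g$ on $V$ that equals $\pm1$
  on the two boundary components.  Together with the fiber coordinate of
  $D^*\S^1$, it defines a map $\Phi\colon X'\to\R^2$ without zeros on
  $\partial X'$.  Let $\sigma$ be the pull-back of a $2$--form of
  integral $1$ supported near the origin.  This gives (2), which is not
  affected by attaching handles away from $Q$.  The map
  $\theta=\Phi/|\Phi|\colon\partial X'\to\S^1$ has degree one on
  $\gamma$ and is constant on $\{1\}\times\S^{n-1}$.

  \emph{Step 3.}  A standard neighborhood of $Q$ contains $D^*Q$ as the
  Liouville hypersurface $\{z=0\}$.  One attaches a Weinstein handle $H$
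  to such a hypersurface by attaching the subcritical handle
  $H\times\Disk{2}$ to the domain (cf.\ \cite{Avdek}).  In this way we
  enlarge $D^*Q$ to $F$.  The map $\theta$ extends over the new handle.
  So does $\tau$, because along the attaching sphere it agrees, up to a
  constant unitary matrix, with the complexified standard framing of the
  core disk.

  If $k=0$, attach to the hypersurface one more handle.  The conormal
  disk bundle of $\gamma$ is a Lagrangian $\S^1\times\Disk{n-1}$ in $F$
  that meets $\fg$ only in $\gamma$.  A coupled $2$--handle along a
  circle $\S^1\times\{*\}$ in its boundary turns it into a disk, whose
  interior we call $R$.  The obstruction to extending $\tau$ over this
  handle is the Maslov number of $\gamma$ with respect to $\tau$, and it
  vanishes because $\gamma$ bounds a disk in $P$.  Near $\gamma$, the
  contact form is $dz-p_\phi\,d\phi-p'\,dq'$, where $\phi\in\S^1$ and
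  $q'$ are coordinates centered at $q_0$.  The substitution
  \begin{equation}\label{eq:legendre}
    x=(\phi,p')\;,\qquad y=(p_\phi,-q')\;,\qquad z_{\mathrm{new}}=z-p'q'
  \end{equation}
  makes $R$ the zero section and $Q$ the conormal of $\gamma$, and it
  takes $\fg\subset\{p'=0,\,z=0\}$ into
  $\{x\in\gamma,\,z_{\mathrm{new}}=0\}$.  Extending these coordinates to
  a thin standard neighborhood of $R$ gives (4).

  \emph{Step 4.}  Call the domain obtained so far $X''$.  Its boundary
  is connected.  Frame $TX''|_{\partial X''}$ by $\tau$, with the first
  vector multiplied by $\theta^k$ if $k\ge1$.  By
  \cite[Theorem~6.6]{KM}, framed surgeries on spheres of dimension at
  most $n$ convert $\partial X''$ into a homotopy sphere.  Their trace
  is framed, hence almost complex, and has handles of index at most
  $n+1$.  Since its dimension is at least $6$, Eliashberg's theorem
  \cite[Theorem~13.1]{CE} makes it a Weinstein cobordism in this
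  homotopy class of almost complex structures.  Attach it to $X''$ to
  obtain $X_k$.  By general position the attaching spheres miss the
  $n$--dimensional sets $\fg$ and $\overline R$, so that (1) and (4)
  hold after shrinking the neighborhoods.  Finally $TX_k$ is trivialized
  over $X''$ and over the trace, and the transition function has
  determinant $\theta^k$.  This proves (3).
\end{proof}

\section{$\Sigma_k$ is a fillable homotopy sphere}\label{sec:sphere}

\subsection{Construction of $\Sigma_k$}\label{sec:construction}

Choose an interior point $e$ of $E$, and a small chart modeled on
$J^1\R^n$ in which $\fg$ is the fiber $\{x=e,\,z=0\}$.  Applying
Section~\ref{sec:saucers} with $\Gamma=\{e\}$, we get a Legendrian
sphere $\Lambda_e$ and Lagrangians $P_e$ and $D_e$ in the cylindrical
end of $X_k$.  If $k=0$, we do the same with $\Gamma=\gamma$ in the
neighborhood of $R\cong\R^n$, using the product coordinates
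\eqref{eq:legendre}, and get $\Lambda_\gamma$, $P_\gamma$ and
$D_\gamma$.  We take the two charts to be disjoint.  \emph{For $k\ge1$,
  all objects with the subscript $\gamma$ are to be omitted.}

Next we attach handles that will cancel the topology created by the
$(+1)$--surgeries.  Choose small disjoint Darboux balls $B_0$, $B_e$,
$B_\gamma$.  The first is centered on $Q$ and is disjoint from $E$ and
from the charts.  The other two are centered on $\Lambda_e$ and
$\Lambda_\gamma$ and lie over $\{x_1<0\}$.  Eliashberg's theorem,
applied to $\S^{n+1}\times\Disk{n+1}$, gives a Legendrian sphere in a
Darboux ball on which surgery is the connected sum with
$\S^n\times\S^{n+1}$.  Put a copy of it into each ball, and push it once
through the Legendrian at the center, so that the two have linking
number $\pm1$.  Enlarge $X_k$ by a collar until $P_e$ and $P_\gamma$ are
cylindrical near its boundary, and then attach Weinstein handles along
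these spheres.  Call the result $X$, and let $Y=\partial X$.  After
shrinking $F$ we still have $F\subset Y$.

The end $[1,\infty)\times Y$ contains, over a small neighborhood of $F$,
a copy $Z$ of the Liouville sector
$\widehat F\times\C_{\operatorname{Re}\ge0}$ \cite[Section~2]{GPS1}.
The Liouville form of the sector differs from the ambient one by the
differential of a compactly supported function, and its boundary at
infinity $\partial_\infty Z$ is a neighborhood of $\fg$ in $Y$.  Fix a
linking disk $\Delta\subset Z$ of $Q$ that lies over a small ball
disjoint from $E$.  Fix also isotopies that move $D_e$ and $D_\gamma$
into $Z$ by shrinking them towards $e$ and $\gamma$ and translating them
upwards.  Their boundaries do not meet $\fg$ during these isotopies.

Now shrink $F$ further, and choose a standard neighborhood
$N=F\times[-\delta,\delta]$ in the interior of $\partial_\infty Z$ that
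is disjoint from
\begin{itemize}
\item the boundary of $\Delta$, and the boundaries of $D_e$ and
  $D_\gamma$ throughout the isotopies,
\item the projections to $Y$ of the cobordisms $C([h_1,h_2])$ for $e$
  and for $\gamma$.
\end{itemize}
The second condition can be met by Proposition~\ref{saucer}.(2).

The disk $E$ is a surgery disk for $\{1\}\times\S^{n-1}\subset Q$ in the
sense of Dimitroglou Rizell \cite{DR}.  His Legendrian ambient surgery
changes $Q$ in an arbitrarily small neighborhood of $E$ into the
surgered manifold, which is here a sphere $\Lambda_0$.  It also provides
an exact Lagrangian cobordism from $Q$ to $\Lambda_0$ that consists of
one $n$--handle and is cylindrical away from that neighborhood.  We take
the neighborhood inside $N$, and disjoint from the three balls and from
the projection of $\Delta$.  Enlarge $X$ by a collar containing this
cobordism, and add the cobordism to $P$.  The $n$--handle cancels the
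$(n-1)$--handle of $\Disk{2}\times\S^{n-1}$, so that we obtain a
Lagrangian disk $P_0\subset X$ with boundary $\Lambda_0\subset N$.

We define $\Sigma_k$ as the result of contact $(+1)$--surgery on the
link $\Lambda_0\cup\Lambda_e\cup\Lambda_\gamma\subset Y$, whose
components are parametrized as boundaries of the disks $P_0$, $P_e$,
$P_\gamma$.  This means that there is a Weinstein cobordism $\cC$ from
$\Sigma_k$ to $Y$, made of $(n+1)$--handles whose belt spheres are the
components of the link.

\begin{propo}\label{homotopysphere}
  The manifold $\Sigma_k$ is a homotopy sphere.
\end{propo}
\begin{proof}
  The manifold $Y$ is the connected sum of a homotopy sphere with one
  copy of $\S^n\times\S^{n+1}$ for each ball $B_j$.  The corresponding
  generator of $H_{n+1}(Y)$ consists of a chain in $B_j$ and a parallel
  copy of the core of the handle.  Its intersection number with
  $\Lambda_i$ is therefore $\pm\delta_{ij}$.  It follows that the
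  $\Lambda_i$ form a basis of $H_n(Y)$, so that $H_n(\cC)=0$.  It also
  follows that the map $H_{n+1}(\cC)\to H_{n+1}(\cC,\Sigma_k)$, which
  counts intersections with the cocores, is onto.  Hence
  $H_n(\Sigma_k)=0$.  For $i<n$ we have
  $\pi_i(\Sigma_k)\cong\pi_i(\cC)\cong\pi_i(Y)=0$, and Poincar\'e
  duality finishes the proof.
\end{proof}

\subsection{The filling of $\Sigma_k$}

\begin{propo}\label{filling}
  The contact manifold $\Sigma_k$ has a strong filling whose first Chern
  class maps $\pi_2$ into $k\Z$.  For $k\ge1$ this is a Liouville
  filling.
\end{propo}
\begin{proof}
  We first make the disks disjoint.  By Proposition~\ref{saucer}.(1),
  the disk $P_e$ meets the cylinder over $\fg$ only above $e$, so it is
  disjoint from $P_0$.  It is also disjoint from $P_\gamma$.  For
  $k\ge1$ nothing more is needed.

  For $k=0$, the disks $P_0$ and $P_\gamma$ meet in the circle
  $c=\{r_1\}\times\gamma$.  The intersection is clean by
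  Propositions~\ref{saucer}.(1) and \ref{domain}.(4).  Consider the
  symplectic forms $\omega_\epsilon=d\lambda+\epsilon\sigma$ for small
  $\epsilon>0$.  They agree with $d\lambda$ near $Y$, $P_e$ and
  $P_\gamma$.  Since $H^2(P_0,\partial P_0)=0$, there is a $1$--form
  $\beta$ on $X$ that vanishes near $Y$ and satisfies $d\beta=\sigma$
  near $P_0$.  By Stokes' theorem $\int_c\beta=1$, and after adding an
  exact form we may assume that $\beta|_{Tc}$ has no zeros.  Moser's
  argument gives diffeomorphisms $\chi_\epsilon$, equal to the identity
  near $Y$ and for $\epsilon=0$, such that
  \begin{equation*}
    \chi_\epsilon^*\omega_\epsilon=d\lambda+\epsilon\,(\sigma-d\beta)\;,
    \qquad \iota_v\,d\lambda=-\beta\quad\text{for }
    v=\partial_\epsilon\chi_\epsilon|_{\epsilon=0}\;.
  \end{equation*}
  Thus $\chi_\epsilon(P_0)$ is Lagrangian for $\omega_\epsilon$.  Near
  $c$, the disks $P_0$ and $P_\gamma$ lie in a common hypersurface,
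  whose tangent space $TP_0+TP_\gamma$ along $c$ is the symplectic
  complement of $Tc$.  The vector field $v$ is transverse to it, because
  $\beta|_{Tc}\ne0$.  Hence $\chi_\epsilon(P_0)$, $P_e$ and $P_\gamma$
  are disjoint for small $\epsilon>0$.

  In both cases we now have a strong filling $X$ of $Y$ in which the
  link bounds disjoint Lagrangian disks, and we remove them as in
  \cite{CET}.  By the Lagrangian neighborhood theorem, the
  identification of the collars of $Y$ extends to a symplectomorphism
  from a neighborhood of the union of $Y$ and the disks in $X$ to a
  neighborhood of the union of $Y$ and the cocores in $\cC$.  Pushing
  $\Sigma_k$ along the Liouville flow of $\cC$, we find a smaller copy
  of $\cC$ inside this neighborhood.  Its complement in $X$ is a strong
  filling of $\Sigma_k$.  For $k\ge1$, the Liouville forms of $X$ and
  $\cC$ differ on the neighborhood by the differential of a function,
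  since $H^1(\Disk{n+1},\S^n)=0$.  Cutting off this function gives a
  Liouville filling.  The claim about $c_1$ follows from
  Proposition~\ref{domain}.(3), because $\pi_2(X_k)\to\pi_2(X)$ is onto.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec:proof}

We first prove statement (b) with $\Sigma_k$ in place of
$(\S^{2n+1},\xi_k)$, and pass to the standard sphere at the end.

\subsection{Partially wrapped Fukaya categories}

For a Liouville sector $Z$ and a closed set $\ff$ in the interior of
$\partial_\infty Z$, called a \emph{stop}, Ganatra, Pardon and Shende
define an $A_\infty$--category $\cW(Z,\ff)$.  Its objects are exact
Lagrangians with cylindrical ends that avoid $\ff$.  We use coefficients
in $\F_2$ and $\Z$--gradings, and we need the following facts.  We will
apply them only to exact manifolds, never to the filling.
\begin{itemize}
\item[(W1)] Objects that are isotopic through objects are isomorphic.
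  Inclusions of sectors and passing to a smaller stop induce functors
  (\cite{GPS1}, \cite{GPS2}).
\item[(W2)] One gets quasi-equivalent categories by adding to the stop a
  standard neighborhood of a Liouville hypersurface, by adding only its
  skeleton, or by removing the neighborhood from the sector
  \cite[Theorem~1.4, Corollary~3.9]{GPS2}.
\item[(W3)] If $\ff\subset\ff'$ and $\ff'-\ff$ is Legendrian, then
  $\cW(Z,\ff)$ is the quotient of $\cW(Z,\ff')$ by the linking disks of
  $\ff'-\ff$ (the stop removal theorem of \cite{GPS2}).
\item[(W4)] For Liouville manifolds with stops there is a K\"unneth
  functor that sends a pair of Lagrangians to their product, made
  cylindrical if necessary \cite[Theorem~1.5]{GPS2}.  It is also shown
  in \cite{GPS2} that the product of a cocore and a linking disk is a
  linking disk of the product stop.
\item[(W5)] The category $\cW(T^*\S^1)$ is generated by a cotangent
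  fiber, whose endomorphism algebra is $\F_2[t,t^{-1}]$ in degree $0$.
  The zero section corresponds to the unique module of dimension one, so
  that it is the cone of $1+t$.
\end{itemize}
We also use that a module which is acyclic on a collection of objects
descends, with the same cohomology, to the quotient by these objects
\cite[Section~3.1]{GPS1}.

\subsection{Floer homology in the filling}\label{sec:floer}

Let $(W,\omega)$ be a semipositive weak filling of $M\#\Sigma_k$.  Take
the connected sum with $M$ along the Liouville trajectory in $\cC$ that
ends at a point of $Y$ away from all our constructions.  This gives a
Weinstein cobordism from $M\#\Sigma_k$ to $M\#Y$.  We complete it at the
positive end and call it $(\cC_M,\lambda)$.  Let $U\subset\cC_M$ be the
complement of the cylinder over the summand $M$.  Up to homotopy, $U$ is
obtained from a punctured homotopy sphere by attaching $(n+1)$--cells.
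Hence $U$ is $2$--connected, and $\det_\C TU$ has a unique
trivialization, which we use for all gradings.  The region $U$ contains
the sector $Z$ and the completed cocores $L_0$, $L_e$, $L_\gamma$.  The
cocores are pairwise disjoint, and $\lambda$ vanishes on them.

Choose a closed $2$--form $\omega_0$ on $M\#\Sigma_k$ that is
cohomologous to $\omega|_{\partial W}$ and supported in the summand $M$.
After attaching a collar to $W$, we may assume that
$\omega=\omega_0+d(r\alpha)$ near $\partial W$, where $\alpha$ is a
given contact form and $r$ is as large as we like \cite{MNW}.  Rescaling
$\lambda$, we obtain a symplectic manifold
\begin{equation*}
  \widehat W=W\cup\cC_M\;,\qquad \omega|_{\cC_M}=\omega_0+d\lambda\;.
\end{equation*}
The map $\pi_2(W)\to\pi_2(\widehat W)$ is onto.  So $\widehat W$ is
semipositive, and it is enough to find the class $A$ in $\widehat W$.

Fix an almost complex structure $J_0$ on $\cC_M$ that is compatible with
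$d\lambda$, and is cylindrical of contact type near $\partial W$, at
infinity and outside $U$.  If the collar was taken long enough, then
$\omega$ tames $J_0$.  Extend $J_0$ to a generic tame structure on $W$.
We use domain dependent almost complex structures that differ from $J_0$
only in the interior of $U$, where they are compatible with $d\lambda$
and cylindrical at infinity.

We need the no escape lemma of Abouzaid and Seidel
\cite[Lemma~7.2]{AS}.  Let $H$ be $\partial W$ or a level set
$\{r=r_0\}$ in the end, and let the almost complex structure be of
contact type near $H$.  Suppose that the part of a non-constant
holomorphic curve above $H$ is compact, and that its boundary lies on
$H$ and on Lagrangians where $\lambda$ has a primitive vanishing along
$H$.  Then this part is empty, since by Stokes' theorem its
$d\lambda$--area is not positive.  For $H=\partial W$ this has two
consequences:
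\begin{itemize}
\item All non-constant holomorphic spheres lie in $W$.
\item An exact Lagrangian in the interior of $U$ bounds no non-constant
  holomorphic disk in $\widehat W$.
\end{itemize}

Floer theory for graded exact Lagrangians in $U$ with disjoint
cylindrical ends can therefore be set up by classical methods.  A
polygon $u$ with boundary on such Lagrangians has a class
$[u]\in\pi_2(\widehat W,U)\cong\pi_2(\widehat W)$.  Its index and its
area differ from the usual expressions in the degrees and actions of the
corners by $2c_1([u])$ and $\omega([u])$.  Polygons of bounded area stay
in a compact set by monotonicity, as in \cite[Section~3.2]{GPS1}.  Every
polygon passes through $U$.  For generic choices, the polygons are
therefore regular, and their interior evaluation maps are transverse to
those of the simple $J_0$--spheres (cf.\ \cite[Section~3.4]{MS}).  By
semipositivity all $J_0$--spheres have $c_1\ge0$, and those with $c_1=0$
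sweep out a set of codimension $4$.  A family of polygons of dimension
at most one misses this set.  A bubble with $c_1>0$ would lower the
index by at least two and leave at most a constant strip, which does not
meet $W$.  Hence no bubbling occurs in moduli spaces of dimension at
most one.

Let $\Pi=\pi_2(\widehat W)/(\ker\omega\cap\ker c_1)$, and let $\K$ be
its graded Novikov ring over $\F_2$.  The degree $d$ part $\K^d$
consists of the sums
\begin{equation*}
  \sum_{A\in\Pi,\;2c_1(A)=d}a_A\,e^A\;,\qquad a_A\in\F_2\;,
\end{equation*}
that have only finitely many terms below any given value of $\omega$.
Counting each strip $u$ with weight $e^{[u]}$ defines graded
$\K$--modules $HF(K,L)$, and counting polygons defines the products.  By
the usual arguments, they are independent of the almost complex
structure in $U$, and invariant under exact isotopies in $U$ that keep
the ends disjoint.

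\begin{propo}\label{module}
  There is an $A_\infty$--module $\cM$ over $\cW(Z,N)$ with
  $H^*\cM(K)\cong HF^*(K,L_0)$.
\end{propo}
\begin{proof}
  The category $\cW(Z,N)$ is the localization of a directed category
  $\mathcal{A}$ at the continuation elements of positive isotopies that
  avoid $N$.  The objects of $\mathcal{A}$ are countably many
  Lagrangians in general position, and its operations count polygons in
  $Z$.  Choose these Lagrangians to be in general position with $L_0$
  too.  Their ends are disjoint from $\partial L_0=\Lambda_0\subset N$.

  Extend the almost complex structures that define $\mathcal{A}$ over
  $\widehat W$, keeping the projection from a neighborhood of
  $\partial Z$ to $\C$ holomorphic.  By the open mapping theorem, a
  polygon in $\widehat W$ with boundary in $Z$ then stays in $Z$
  \cite[Lemma~2.41]{GPS1}.  This argument is local near $\partial Z$.
  Choose consistent generic data for polygons whose last side lies on
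  $L_0$.  The ends of their one-dimensional moduli spaces consist either
  of two such polygons, or of one such polygon and one that is counted
  in $\mathcal{A}$.  Thus $K\mapsto CF(K,L_0)$ is a module over
  $\mathcal{A}$.

  It descends to the localization if continuation elements act by
  isomorphisms on cohomology, and this is seen as in the exact case.
  The continuation element of a positive isotopy $K_s$ is the product of
  those of its short pieces, so assume that the isotopy is short.  After
  a compactly supported perturbation of $L_0$, which does not affect the
  claim, all $K_s$ are transverse to $L_0$.  The continuation element
  counts disks with one puncture whose boundary moves along $K_s$, and
  these stay in $Z$.  By gluing, multiplication with it is homotopic to
  the map that counts strips with one side on $L_0$ and the other side
  moving along $K_s$.  For a short isotopy, this map is the obvious
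  bijection of generators plus terms whose energy is bounded away from
  zero.  It is therefore invertible over $\K$.
\end{proof}

The disk $\Delta$ meets $L_0$ in a single transverse point.  With a
suitable grading of $\Delta$ we get
\begin{equation}\label{eq:rankone}
  H^*\cM(\Delta)\cong\K\;.
\end{equation}

\subsection{The module $\cM$ vanishes on $D_e$ and $D_\gamma$}

\begin{propo}\label{vanishing}
  We have $HF(D_e,L_0)=0$, and for $k=0$ also $HF(D_\gamma,L_0)=0$.
\end{propo}
\begin{proof}
  Let $\Gamma$ stand for $e$ or $\gamma$.  The cocores are disjoint, so
  $HF(L_\Gamma,L_0)=0$.  The part of the chart over $\{x_1>0\}$ was not
  touched by the handles in Section~\ref{sec:construction}.  We can thus
  apply Proposition~\ref{saucer}.(3) in the cylindrical end, and obtain
  a Lagrangian $L$ whose end is $C([h_2,h_0,h_1,h_2])$ and which
  satisfies $HF(L,L_0)=0$.

  Choose a level $r_0$ near which this function equals $h_1$.  Below
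  $r_0$, one component of $L$ is the truncation of $D_\Gamma$.  Above
  $r_0$, the Lagrangian $L$ coincides with $C([h_1,h_2])$, and by the
  choice of $N$ it is disjoint from $L_0$ there.  Make the intersections
  transverse by a small perturbation below $r_0$, and choose the almost
  complex structures to be of contact type near $r_0$.  The primitive
  \eqref{eq:primitive} vanishes along $\{r=r_0\}$.  By the no escape
  lemma, all strips between $L$ and $L_0$ stay below $r_0$, and so do
  all strips between $D_\Gamma$ and $L_0$.  The side of a strip is
  connected, so it remains in one component of $L\cap\{r\le r_0\}$.
  Hence $CF(D_\Gamma,L_0)$ is a direct summand of the acyclic complex
  $CF(L,L_0)$.
\end{proof}

The isotopies that move $D_e$ and $D_\gamma$ into $Z$ avoid $N$ at
infinity.  We keep the names for the resulting objects of $\cW(Z,N)$, on
which $\cM$ is then acyclic.

\subsection{The monodromy along $\gamma$}

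By (W2), we can regard $\cM$ as a module over $\cW(Z,\fg)$.  The set
$\fg-Q$ is the interior of $E$.  It is connected, and $D_e$ is its
linking disk.  By Proposition~\ref{vanishing} and (W3), the module $\cM$
descends to $\cW(Z,Q)$, and \eqref{eq:rankone} continues to hold.

Suppose first that $k\ge1$.  Rotate a small linking disk of $Q$ once
around the $\S^1$--factor of a standard neighborhood of $Q$.  At the
point where the disk meets the cylinder over $Q$, the two tangent spaces
stay transverse, so that they form loops with the same Maslov number.
By Proposition~\ref{domain}.(3), the disk returns with its grading
shifted by $\pm2k$.  It follows from (W1) that $\Delta\cong\Delta[2k]$
in $\cW(Z,Q)$, and \eqref{eq:rankone} gives $\K^{2k}\cong\K^0\ne0$.
Hence there is a spherical class $A$ with $c_1(A)=k$.

Now let $k=0$.  Write
\begin{equation*}
  \bigl(T^*Q\times\C,\;Q\times\{\pm\infty\}\bigr)
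  =T^*\S^1\times
  \bigl(T^*\S^{n-1}\times\C,\;\S^{n-1}\times\{\pm\infty\}\bigr)\;,
\end{equation*}
and let $\Delta'$ be a small linking disk of $\S^{n-1}\times\{+\infty\}$
in the second factor.  By (W2), the category of the left-hand side is
that of the sector $T^*Q\times\C_{\operatorname{Re}\ge0}$ with the stop
$Q\times\{+\infty\}$.  This sector embeds into $Z$, identifying a
neighborhood of its stop with the standard neighborhood of $Q$.  Taking
the product with $\Delta'$ as in (W4), we obtain a functor
\begin{equation*}
  \cW(T^*\S^1)\longrightarrow\cW(Z,Q)\;.
\end{equation*}
It respects the standard grading of $T^*\S^1$, because $\gamma$ has
Maslov number zero.  It sends the cotangent fiber to a linking disk of
$Q$, which we grade so that it is isomorphic to $\Delta$.  It sends the
zero section to $\S^1\times\Delta'$.  This Lagrangian is already
cylindrical, and it is isotopic to $D_\gamma$, because the substitution
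\eqref{eq:legendre} does not involve the factor $T^*\S^1$.

By (W5), the object $D_\gamma$ is thus, up to a shift, the cone of $1+t$
for an automorphism $t$ of $\Delta$ of degree $0$.  As $\cM$ is acyclic
on $D_\gamma$, both $t$ and $1+t$ act invertibly on
$H^0\cM(\Delta)\cong\K^0$.  The only automorphism of a one-dimensional
vector space over $\F_2$ is the identity, and so $\K^0\ne\F_2$.  This
means that $\Pi$ contains a class $A\ne0$ with $c_1(A)=0$.  By the
definition of $\Pi$ we have $\omega(A)\ne0$, and after changing the sign
of $A$ if necessary, $\omega(A)>0$.  This proves statement (b) for
$\Sigma_k$.

\subsection{The sphere can be made homotopically standard}

Because $M$ was arbitrary, statement (b) holds for every contact
manifold that has $\Sigma_k$ as a connected summand.  The group of
homotopy $(2n+1)$--spheres is finite \cite{KM}, so by
Proposition~\ref{homotopysphere} some connected sum $\Sigma$ of copies
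of $\Sigma_k$ is diffeomorphic to $\S^{2n+1}$.  The homotopy classes of
almost contact structures on $\S^{2n+1}$ form a group under connected
sum, in which the standard structure is zero.  Let $a$ be the class of
$\Sigma$.

Bowden, Crowley and Stipsicz \cite[Theorem~1.2]{BCS} show that an almost
contact structure on $\S^{2n+1}$, $n\ge2$, is realized by a Stein
fillable contact structure if and only if its class vanishes in the
bordism group $\Omega_{2n+1}(BU\langle n+1\rangle)$ associated with the
$n$--connected cover of $BU$.  This class is additive under connected
sum.  The bordism group is finite, since it is finitely generated and
$BU\langle n+1\rangle$ has no rational homology in odd degrees.  If $m$
is its order, then $-ma$ is realized by the boundary $\Sigma'$ of a
Stein domain.  This domain has $\pi_2=0$, because its boundary does.

Define $(\S^{2n+1},\xi_k)$ as the connected sum of $\Sigma'$ with $m$
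copies of $\Sigma$.  It is homotopically standard and satisfies (b).
The boundary connected sum of the Stein domain with the fillings from
Proposition~\ref{filling} shows (a).  This completes the proof of
Theorem~\ref{main}.\qed

\end{document}
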